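\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Defn}[equation]{Definition}
\def\F{\mathbb F_q}\def\K{\mathbb K}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\O{\mathcal O}\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cY{\mathcal Y}
\def\p{\mathfrak p}\def\n{\mathfrak n}\def\fa{\mathfrak a}\def\fb{\mathfrak b}
\def\fc{\mathfrak c}\def\fm{\mathfrak m}\def\e{\mathbf e}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}\DeclareMathOperator{\rank}{rank}

\begin{document}
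\title{Minimal degrees in supercharacters of the finite unitriangular groups and the conjectures of Lehrer and Isaacs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U_n(q)$ be the unitriangular group over the field with $q$ elements. We sharpen the lower bound of Dipper and Guo for the degrees of the irreducible constituents of an Andr\'e-Yan supercharacter. In particular, each has at least the square root of the degree of the supercharacter. We then show that their polynomiality theorem does not extend to all irreducible characters. For every sufficiently large $n$ there is an $e$ such that the number of irreducible characters of $U_n(q)$ of degree $q^e$ is not a polynomial in $q$, even if $q$ is restricted to large primes. This disproves the conjectures of Lehrer and Isaacs.
\end{abstract}

\section{Introduction}
Let $q$ be a power of a prime $p$, and write $U=U_n(q)$ for the group of unitriangular $n\times n$-matrices over $\F_q$. The degree of an irreducible complex character of $U$ is a power of $q$ \cite{Isaacsq}. We denote by $N_{n,e}(q)$ the number of those of degree $q^e$. Higman's conjecture \cite{higman} asserts that $\sum_eN_{n,e}(q)$ is a polynomial in $q$. Lehrer \cite{lehrer} conjectured the same for each $N_{n,e}(q)$, and Isaacs \cite{Isaacs2} conjectured that $N_{n,e}(q)\in\N[q-1]$.

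Isaacs' conjecture is known for $n\leq13$ by Evseev \cite{evseev}, for $e\leq 8$ by Marberg \cite{marberg}, and for the three largest degrees \cite{Isaacs2}, \cite{le1}. On the other hand Halasi and P\'alfy \cite{HP} found pattern groups whose class number is not a polynomial. Pak and Soffer \cite{PS} showed that such a class number occurs as a term in an expansion of the class number of $U_{59}(q)$. This decides none of the three conjectures, since terms which are not polynomials may cancel.

\smallskip

The supercharacters of Andr\'e \cite{andre} and Yan \cite{yan} divide the irreducible characters into families. To a supercharacter of degree $q^a$ there belongs a set $\p$ of main conditions, with $b$ hook intersections, say. Dipper and Guo \cite{DG} showed that its constituents have degree at least $q^{a-b}$, and that this bound is attained exactly when $\p$ is hook disconnected. They showed further that the characters attaining it are counted by a polynomial in $\N[q-1]$. Another class of supercharacters, those without three mutually intersecting hooks, has been decomposed by Lim \cite{lim}.

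\smallskip

Our first main result (\ref{bound}) raises the bound to $q^{a-b+c/2}$ for all $q$, where $c$ is the number of hook connected triples in $\p$. So the bound improves whenever the old one is not attained. For a class of sets $\p$ containing the hook disconnected ones this gives the exact minimal degree (\ref{exact}).

Our second main result (\ref{main}) is that \emph{Lehrer's conjecture, and with it Isaacs' conjecture, is false for every sufficiently large $n$}. The failure is not caused by small characteristic. It comes from the M\"obius-Kantor configuration, and so from the residue of $q$ modulo $3$. We obtain no numerical bound for $n$, and we do not decide Higman's conjecture.

\smallskip

The proof has to exclude cancellation. We work to the lowest order in $q-1$ at which a supercharacter can contribute something other than a polynomial. A pole of the generating function of all the $N_{n,e}$ singles out a two parameter family of supercharacters (section 5). Their constituents are described by chains of lattices (section 4). We consider those whose degree is close to the square root bound. They differ from a rigid pattern in boundedly many places (section 6). The cheapest such local deviation which is not counted by a polynomial is determined in section 7, and all its contributions have the same sign. In section 8 we show that they outweigh the remaining terms.

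\medskip

We use the following notation. Unlike \cite{DG} we take $U=1+\n$ upper triangular. Here $\n=\n_n$ and $\fb=\fb_n$ are the algebras of strictly upper triangular and of upper triangular matrices. The trace form identifies $\n^*$ with $M_n(\F)/\fb$. For $\lambda\in\n^*$ let $2e(\lambda)$ be the rank of the form $\tr(\lambda[x,y])$ on $\n$. Its radical is $\{y\in\n\mid[\lambda,y]\in\fb\}$, and the coadjoint orbit of $\lambda$ has $q^{2e(\lambda)}$ elements. Standard basis vectors are written $\e_i$. We fix a nontrivial character $\theta$ of $(\F,+)$ and put $v=q-1$.

\section{Supercharacters and their endomorphism rings}

\begin{Defn}
A set $\p$ of {\bf main conditions} is a set of pairs $(i,k)$ with $1\leq i<k\leq n$, called {\bf arcs}, whose left ends $i$ are distinct and whose right ends $k$ are distinct. For arcs $\alpha=(i,k)$ and $\beta=(j,l)$ we write $\alpha\to\beta$ if $i<j<k<l$. This means that their hooks intersect. A triple $\alpha\to\beta\to\gamma$ is {\bf connected} if $\gamma$ begins where $\alpha$ ends. We put
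\[
a=\sum_{(i,k)\in\p}(k-i-1),\qquad b=\#\{\text{pairs }\alpha\to\beta\},\qquad c=\#\{\text{connected triples}\}.
\]
Thus $\p$ is hook disconnected in the sense of \cite{DG} if and only if $c=0$. The matrix $A_\p$ maps $\e_i$ to $\e_k$ for $(i,k)\in\p$ and kills the other basis vectors.
\end{Defn}

Let $\mathfrak g$ be a finite nilpotent $\F$-algebra and $\lambda\in\mathfrak g^*$. Put $\theta_\lambda(1+x)=\theta(\lambda(x))$ and
\[
\mathfrak l=\{x\mid\lambda(x\mathfrak g)=0\},\qquad \mathfrak s=\{x\mid\lambda(x\mathfrak l)=0\}.
\]
Then $\mathfrak l\subseteq\mathfrak s$ are subalgebras, and $\theta_\lambda$ is a linear character of $1+\mathfrak l$.

\begin{Theorem}[Andr\'e, Nicol\'as {\cite[4.2]{AN}}, see {\cite[3.1]{marberg2}}]\label{AN}
Induction is a bijection from the irreducible constituents of $\Ind_{1+\mathfrak l}^{1+\mathfrak s}\theta_\lambda$ to those of the supercharacter $\chi_\lambda=\Ind_{1+\mathfrak l}^{1+\mathfrak g}\theta_\lambda$.
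\end{Theorem}

For $\mathfrak g=\n$ and $\lambda=A_\p$ we obtain a supercharacter $\chi_\p$ of degree $q^a$. It has $v^{|\p|}$ conjugates under the diagonal matrices. Every irreducible character of $U$ occurs in exactly one conjugate of exactly one $\chi_\p$ \cite{andre}, \cite{yan}.

The endomorphism ring of $\chi_\p$ has been described in \cite{andre2}, \cite{le2}, \cite{marberg} and \cite{DG}. We use Marberg's version. Let $\fc_\p$ be the algebra with basis $x_0$ and $x_{\alpha\beta}$ for $\alpha\to\beta$. The product $x_{\alpha\beta}x_{\beta\gamma}$ is $x_{\alpha\gamma}$ if $\alpha\to\gamma$, and it is $x_0$ if the triple is connected. All other products of basis elements are zero.

\begin{Theorem}[{\cite[sections 2 and 3]{marberg}}]\label{cross}
The irreducible constituents of $\chi_\p$ of degree $q^{a-b+f}$ are in bijection with the irreducible representations of $1+\fc_\p$ of degree $q^f$ in which $1+ux_0$ acts as $\theta(u)$ for all $u\in\F$.
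\end{Theorem}

Let $\zeta_\p=\sum t^e$, with one term for each irreducible constituent of $\chi_\p$, where $q^e$ is its degree. Then
\[
\zeta_n:=\sum_eN_{n,e}(q)t^e=\sum_\p v^{|\p|}\zeta_\p .
\]
For $p>n$ the orbit method \cite{kazhdan}, \cite{sangroniz} matches the constituents of degree $q^e$ with the coadjoint orbits of size $q^{2e}$ in $UA_\p U$, see \cite[2.4]{marberg}. As $g_1A_\p g_2$ is conjugate to $A_\p g_2g_1$, there is an integer $r$ depending only on $\p$ such that
\begin{equation}\label{orbit}
\zeta_\p=q^{r}\sum_{g\in U}(t/q^2)^{e(A_\p g)}\qquad(p>n).
\end{equation}

\begin{Lemma}\label{local}
1) Inserting an isolated point under $h$ arcs multiplies $\zeta_\p$ by $t^h$. Inserting there two adjacent points joined by an arc multiplies it by $t^{2h}$.

2) Suppose that $\alpha\in\p$ ends and $\gamma\in\p$ begins at $j$, and that $h-1$ arcs pass over $j$. Split $j$ into two adjacent points. Let $\p^+$ be the result in which $\alpha\to\gamma$, and $\p^-$ the one in which $\alpha$ and $\gamma$ are disjoint. Then $\zeta_{\p^+}=t\zeta_{\p^-}+vt^h\zeta_\p$.
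\end{Lemma}
\begin{proof}
In 1) only $a$ changes in \ref{cross}. In 2) the element $x_{\alpha\gamma}$ annihilates $\fc_{\p^+}$ from both sides. So each representation in \ref{cross} factors through the quotient by $x_{\alpha\gamma}-\kappa x_0$ for exactly one $\kappa\in\F$. For $\kappa=0$ this quotient is $\fc_{\p^-}$. For $\kappa\neq0$ it is $\fc_\p$, after rescaling the basis elements other than $x_0$. The value of $a-b$ for $\p^+$ exceeds that for $\p^-$ by $1$ and that for $\p$ by $h$.
\end{proof}

\section{The irreducibles of minimal degree}
In this section $q$ is arbitrary.

\begin{Theorem}\label{bound}
Every irreducible constituent of $\chi_\p$ has degree at least $q^{a-b+c/2}$.
\end{Theorem}
\begin{proof}
Let $V$ be a module as in \ref{cross}. We show that the image of the group algebra in $\End(V)$ has dimension at least $q^c$. Order the arcs by their left ends. For an arc $\beta$ consider the abelian subgroups
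\[
R_\beta=1+\langle x_{\beta\gamma}\mid\beta\to\gamma\rangle,\quad C=1+\langle x_{\alpha\beta}\mid\alpha\to\beta\rangle,\quad Z=1+\langle x_0,\,x_{\alpha\beta}x_{\beta\gamma}\mid\alpha\to\beta\to\gamma\rangle .
\]
Let $\cA\subseteq\End(V)$ be the unital algebra generated by the $R_{\beta'}$ with $\beta'>\beta$, and let $\cA'$ be generated by $\cA$ and $R_\beta$. It suffices to prove $\dim\cA'\geq q^{r}\dim\cA$, where $r$ is the number of connected triples with middle arc $\beta$.

The group $Z$ commutes with $R_\beta$ and $C$, and $C$ commutes with $\cA$. For linear forms $\mu$ on $Z-1$ and $\nu$ on $R_\beta-1$ let $E_\mu,E_\nu\in\End(V)$ be the idempotents belonging to $\theta_\mu$ and $\theta_\nu$. Only forms with $\mu(x_0)=1$ occur. Let $W_\nu$ be the space of linear forms on $\cA$ which factor through $x\mapsto E_\nu x$. Define $W_{\mu\nu}\subseteq W_\nu$ in the same way with $E_\mu E_\nu$. Then
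\[
\dim\cA'\geq\sum_\nu\dim E_\nu\cA=\sum_\nu\dim W_\nu,\qquad \cA^*=\sum_{\mu,\nu}W_{\mu\nu}.
\]
For $1+u\in C$ and $1+y\in R_\beta$ we have $(1+u)(1+y)(1+u)^{-1}=(1+y)(1+uy)$. Hence $W_{\mu\nu}$ does not change if we add the form $y\mapsto\mu(uy)$ to $\nu$. List the connected triples $\alpha_i\to\beta\to\gamma_i$ by increasing right end of $\alpha_i$. The $r\times r$-matrix with entries $\mu(x_{\alpha_i\beta}x_{\beta\gamma_j})$ is unitriangular, so there are at least $q^r$ such forms. Thus each $W_{\mu\nu}$ lies in at least $q^r$ of the spaces $W_{\nu'}$. Choosing a basis of $\cA^*$ in the union of the $W_{\mu\nu}$ gives $\sum_\nu\dim W_\nu\geq q^r\dim\cA$.
\end{proof}

Let $(j,k)$ follow $(i,j)$ whenever $i<j<k$ and $(i,k)\in\p$. This divides the positions above the diagonal into {\bf chains}. A chain with $r\geq3$ members contributes $r-1$, $r-2$ and $r-3$ to $a$, $b$ and $c$ respectively. A chain with two members contributes $1$ to $a$ only. Let $c'$ be the number of chains with $r\geq4$ even. Then $c'\leq c$ and $c'\equiv c\bmod 2$. The character in part 2) below comes from the iteration in \cite{marberg2}.

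\begin{Cor}\label{exact}
1) Every irreducible constituent $\psi$ of a supercharacter $\chi$ of $U$ satisfies $\psi(1)^2\geq\chi(1)$.

2) If $c'\leq1$, the minimal degree of a constituent of $\chi_\p$ is $q^{a-b+\lceil c/2\rceil}$. It is attained by a character induced from a linear character of a pattern subgroup.
\end{Cor}
\begin{proof}
Chain by chain we have $2(a-b)+c\geq a$, which gives 1). For $\lambda=A_\p$ the algebra $\mathfrak l$ is spanned by the last members of the chains, and $\mathfrak s$ by all but the penultimate members. Apply \ref{AN} to $\n$, then to $\mathfrak s$, and so on. We arrive at a pattern subgroup on which $\theta_\lambda$ is a linear character, and this character induces to an irreducible constituent of $\chi_\p$. Each chain has lost $\lfloor r/2\rfloor$ members, so the degree is $q^{a-b+(c+c')/2}$.
\end{proof}

\section{Walks of lattices}
From now on $q$ is a prime, and we identify functions of $q$ which agree for all large $q$. Let $\cP=\Q[q,q^{-1}]$, $\O=\F[[z]]$ and $\K=\F((z))$.

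\begin{Defn}
The set $\p$ has {\bf type} $(h,m)$ if $n=m+2h$, its left ends are $1,\dots,n-h$, and its right ends are $h+1,\dots,n$. Then $a=(h-1)(m+h)$.

A {\bf walk} of type $(h,m)$ consists of $\O$-lattices $\O^h=L_0\subset L_1\subset\dots\subset L_m$ in $\K^h$ with $\dim L_j/L_{j-1}=1$, together with lattices
\[
R'_k=\O f_1+\dots+\O f_k+z^2L_m\qquad(0\leq k\leq h)
\]
for some basis $f_1,\dots,f_h$ of $L_m$. We put $R_k=\O\e_1+\dots+\O\e_k+z^2L_0$.
\end{Defn}

Identify $\K^h/zL_0$ with $\F[z^{-1}]^h$, and let $x$ be multiplication by $z^{-1}$ on this space. Then $zx=1$. A walk gives a complete flag in $V_n=z^{-1}L_m/zL_0$, namely
\[
V_k=\langle\e_1,\dots,\e_k\rangle,\quad V_{h+j}=L_j/zL_0,\quad V_{h+m+k}=V_{h+m}+\langle z^{-1}f_1,\dots,z^{-1}f_k\rangle\quad(k\leq h).
\]
Let $\lambda$ be the endomorphism of $V_n$ which equals $x$ on $V_{h+m}$ and kills the $z^{-1}f_k$. By means of the flag we regard $\lambda$ as an element of $\n^*$.

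\begin{Lemma}\label{walks}
The walks of type $(h,m)$ are the disjoint union of sets $\mathcal W_\p$, for $\p$ of type $(h,m)$. There is a map $U\to\mathcal W_\p$ whose fibres have $q^{r}$ elements, with $r$ depending only on $\p$, such that $e(A_\p g)=e(\lambda)$ for the image of $g$.
\end{Lemma}
\begin{proof}
The vectors $u_k=g^{-1}\e_k$ run independently through $\e_k+\langle\e_1,\dots,\e_{k-1}\rangle$. The matrix $A_\p g$ maps $u_i$ to $\e_k$ for $(i,k)\in\p$ and kills the last $h$ of the $u_k$. Embed $\F^n$ in $\F[z^{-1}]^h$ by keeping $\e_1,\dots,\e_h$ and putting successively $\e_k=xu_i$.

When $V_{k-1}$ has been constructed, $zV_{k-1}$ is spanned by the $u_i$ used so far. The $h$ vectors $\e_i$ with $i<k$ and $u_i$ unused form a basis of $V_{k-1}/zV_{k-1}$. The possible $z$-stable spaces $V_k$ correspond to the lines of this quotient. The choice of the arc ending at $k$ selects a Schubert cell of lines, and $u_i$ covers this cell evenly. The last $h$ choices give in this way all complete flags of $L_m/zL_m$. Finally the vectors $z^{-1}f_k=u_{h+m+k}$ cover evenly the $q^{\binom h2}$ chains $(R'_k)$ over a given flag.
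\end{proof}

Give $M_h(\K)$ the symmetric form whose value at $X,Y$ is the coefficient of $z$ in $\tr XY$. The lattice
\[
\Gamma_0=\n_h+z\fb_h+z^2M_h(\O)
\]
is self-dual and closed under multiplication. Let $\Gamma'$ be defined in the same way in the basis $f_1,\dots,f_h$. Put
\[
H_j=\Hom(L_j,L_{j-1}),\qquad\Gamma_j=(\Gamma_{j-1}\cap H_j)+H_j^\perp .
\]
Since $H_j^\perp=z^2\Hom(L_{j-1},L_j)\subseteq H_j$, all $\Gamma_j$ are self-dual. The {\bf excess} of the walk is
\[
\ex=\sum_{j=1}^m\dim\Gamma_{j-1}/(\Gamma_{j-1}\cap H_j)+\dim\Gamma_m/(\Gamma_m\cap\Gamma').
\]

\begin{Theorem}\label{excess}
We have $2e(\lambda)=a+\ex$.
\end{Theorem}
\begin{proof}
Let $\cY_j$ be the space of $\F$-linear endomorphisms $y$ of $z^{-1}L_j/zL_0$ with $yV_i\subseteq V_{i-1}$ and $(xy-yx)V_i\subseteq V_i$ for all $i\leq h+j$. As $u-xzu\in V_h$ for all $u$, the commutator $zy-yz$ has its image in $zV_{h+j}$. So $y$ induces an $\O$-linear endomorphism of $z^{-1}L_j/zL_j$. We claim that $\Gamma_j$ is the set of all lifts $X\in\End(L_j)$ of these endomorphisms. For $j=0$ this is immediate, and $\dim\cY_0=h^2$.

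Elements of $\cY_j$ restrict to elements of $\cY_{j-1}$. Write $V_{h+j}=V_{h+j-1}+\F w$. An element $y\in\cY_{j-1}$ with lift $X$ extends if and only if $yw\in V_{h+j-1}$, that is $X\in H_j$. The extensions are given by the choices of $y(xw)\in xyw+V_{h+j}$. Their lifts lie in $X+\Hom(z^{-1}L_{j-1},zL_j)=X+H_j^\perp$. They induce $q^h$ different maps, and $H_j^\perp/z^2\End(L_j)$ has dimension $h$. So the lifts fill this coset. This proves the claim, and it shows that
\[
\dim\cY_j=\dim\cY_{j-1}+h+j-\dim\Gamma_{j-1}/(\Gamma_{j-1}\cap H_j).
\]
The radical of the form attached to $\lambda$ consists of the $y\in\cY_m$ with $y(z^{-1}f_k)\in V_{h+m+k-1}$ and $\lambda y(z^{-1}f_k)\in V_{h+m+k}$ for all $k$. This says that $X\in\Gamma'$. So its dimension is $h^2+\sum_j(h+j)-\ex=\binom n2-a-\ex$.
\end{proof}

Let $\p$ be any set of main conditions without isolated points. Its arcs form paths, called {\bf strands}. Let $\pi$ be a partition of the set of strands. Its parts are the {\bf components}, and we also regard them as subsets of $\{1,\dots,n\}$. A component with one strand is a {\bf probe}. The {\bf corank} of $\pi$ is the number of strands minus the number of components. Let $U_\pi\leq U$ be the group of matrices which are block diagonal for $\pi$. For $g\in U_\pi$ the form attached to $A_\p g$ is an orthogonal sum over the unordered pairs $\{C,C'\}$ of components, where $C=C'$ is allowed. We write accordingly $e=\sum e(C,C')$.

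In type $(h,m)$ the strands begin at $1,\dots,h$, so $\pi$ is a partition of $\{1,\dots,h\}$. A walk is {\bf split} by $\pi$ if all $L_j$ and $R'_k$ are the direct sums of their parts in the spaces $\K^C$. We then choose each $f_k$ in one of these spaces. The {\bf word} of a split walk is the sequence of the $n$ components in which the flag $(V_i)$ grows. A split walk is the same as a word together with a walk for each component. So \ref{walks} holds as well for $U_\pi$ and the split walks. The lattices $\Gamma_j$ decompose, and $\ex=\sum\ex(C,C')$ with $\ex(C,C')\geq0$. By \ref{excess} the difference $2e(C,C')-\ex(C,C')$ depends only on the word. For a probe $C$ we have $\ex(C,C)=0$.

\begin{Lemma}\label{tree}
Let $\p$ have no isolated points, and let $\pi$ have corank at most one. Then the number of $g\in U_\pi$ with prescribed values of all $e(C,C')$ lies in $\cP$.
\end{Lemma}
\begin{proof}
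On a probe $A_\p g$ is constant modulo $\fb$. So we may assume that there is a component $C$ with two strands. No three of its arcs intersect mutually, so its group in \ref{cross} is abelian modulo $1+\F x_0$. Hence all the representations in \ref{cross} have one degree, and $e(C,C)$ is constant.

Let $\lambda$ be the block of $A_\p g$ on $V=\F^C$. Consider a probe with points $y_0<\dots<y_r$. Let $V^j\subseteq V$ be spanned by the points to the left of $y_j$, and put $V^{r+1}=0$. The contribution of this pair to $e$ is the rank of
\[
\bigoplus_{j\leq r} V^j\to\bigoplus_{j\leq r} V/V^j,\qquad(u_j)\mapsto(\lambda u_j-u_{j+1}).
\]
Solving the equations one after the other shows that this rank is $\sum_j\dim(T_j+V^{j+1})/V^j$, where
\[
T_0=\lambda V^0+V^0,\qquad T_{j}=\lambda(T_{j-1}\cap V^{j})+V^{j}.
\]
Number the points of $C$ consecutively, and let $V_i$ be spanned by the first $i$. Let $k$ be the later of the two initial points of the strands, and $k'$ the earlier of the two final points. If $k'<k$, then $\lambda$ is constant modulo $\fb$. Otherwise the points $k-1,\dots,k'+1$ carry a set of type $(2,m)$, and all other arcs of $C$ join neighbours. So $\lambda$ is given by a walk, with $V_{k'+1}/V_{k-2}=z^{-1}L_m/zL_0$.

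As long as $V^j\subseteq V_{k-1}$, the space $T_j$ depends only on the order of the points, and $T_j+V_{k-2}$ corresponds to $zL_0$, $R_1+zL_0$ or $z^{-1}R_1$. For $V_k\subseteq V^j\subseteq V_{k'-1}$ the recursion is one of lattices, with $z^{-1}$ in place of $\lambda$. For $V^j\supseteq V_{k'}$ the space $T_j$ is $V^j$ or $V^j+\lambda V^j$. Which one occurs is decided by the order of the points and by the position of the last lattice relative to $V_{k'}$ and $\{u\in V_{k'}\mid\lambda u\in V_{k'}\}$. These two spaces correspond to $L_m+z^{-1}R_1'$ and $z^{-1}R_1'$. So all ranks are computed from $R_1,L_0,\dots,L_m,R_1'$ by forming sums, intersections and multiples. The same holds for the arcs of $C$, by the proof of \ref{walks}.

The homothety classes of lattices in $\K^2$ form a $(q+1)$-regular tree \cite[II.1]{serre}. The walk is a path in it. It takes two fixed steps from $R_1$ to $L_0$, then $m$ arbitrary steps, and then two steps to a vertex $R'_1$ at distance two from $L_m$. The sum and the intersection of two lattices lie on the geodesic between them, at places determined by their distance and volumes. Hence all ranks depend only on which vertices of the path coincide. The number of paths with prescribed coincidences is a product of factors $1$ and $q+1-i$.
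\end{proof}

\section{Counting functions}
Let $\mathcal I$ be the $\cP$-module generated by the integer valued functions of $q$, and put $\cM=\cP+v^2\mathcal I$. Let $\omega(q)$ be $1$ if $q\equiv1\bmod3$, and $0$ otherwise.

\begin{Lemma}\label{delta}
There is a $\Q$-linear map $\delta:\cM\to\Q$ which vanishes on $\cP+v\cM$ and satisfies $\delta(v^2\omega)=1$. If $f\in\cM$ and $v^Nf\in\cP+v^{N+1}\cM$, then $\delta f=0$.
\end{Lemma}
\begin{proof}
The elements of $\mathcal I$ are $5$-adically bounded. By Dirichlet's theorem each of the two nonzero classes modulo $3$ contains primes tending $5$-adically to $1$. Hence $P\in\cP$ and $P/v^N\in\mathcal I$ imply $P/v^N\in\cP$, which gives the last statement. If $v^2\omega\in\cP+v\cM$, the same argument gives $\omega\in\cP+v\mathcal I$. Then $\omega$ would have a $5$-adic limit at $1$, which is false.
\end{proof}

Thus $\delta(Pf)=P(1)\delta f$ for $P\in\cP$. We apply $\delta$ to polynomials in $t$ coefficientwise.

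\begin{Prop}\label{torus}
Let $\p$ have no isolated points. For every $\pi$ the number of $g\in U_\pi$ with prescribed values of all $e(C,C')$ lies in $\cM$. Moreover $\zeta_\p\in\cM[t]$ and
\[
\delta\zeta_\p=\sum_{\pi\text{ of corank }2}\delta\sum_{g\in U_\pi}t^{e(A_\p g)}.
\]
\end{Prop}
\begin{proof}
Sort the $g$ by the finest partition $\pi'$ with $g\in U_{\pi'}$. The invertible diagonal matrices which are constant on strands commute with $A_\p$. They act on the $g$ by conjugation and preserve all ranks. The orbits have length $v^r$, where $r$ is the corank of $\pi'$. So $\pi'$ contributes a multiple of $v^r$. If $r\leq1$, it contributes an element of $\cP$ by \ref{tree}. Now use (\ref{orbit}).
\end{proof}

Let $Z_{h,m}$ be the sum of the $\zeta_\p$ over all $\p$ of type $(h,m)$.

\begin{Theorem}\label{pole}
Suppose that $\delta Z_{h,m}\neq0$ for some $h\geq 1$ and $m\geq0$. Then $\zeta_n\notin\cP[t]$ for all sufficiently large $n$.
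\end{Theorem}
\begin{proof}
Take $m$ minimal for this $h$, and put $N=h+m$. For $\p$ on $r$ points let the height $h_i$, $0\leq i\leq r$, be the number of arcs over the gap between $i$ and $i+1$. By \ref{local}\,1) we have
\begin{equation}\label{gf}
\sum_{n\geq0}\zeta_nX^{-n-1}=\sum_{\p\text{ without isolated points}}v^{|\p|}\zeta_\p\prod_{i=0}^r\frac1{X-t^{h_i}} .
\end{equation}
Read this identity with coefficients in $\Q(t)\otimes\cM/(\cP+v^{N+1}\cM)$. Only the finitely many $\p$ with $|\p|\leq N$ survive, so it is a rational function of $X$. We compute the coefficient of $(X-t^h)^{-m-1}$.

A contributing $\p$ has at least $m+1$ gaps of height $h$. At least $h$ arcs begin before the first of them, and at least one begins between any two. As $|\p|\leq h+m$, equality holds throughout. So $\p$ consists of $h$ left ends, then $m$ segments, then $h$ right ends. Each segment is one of the following:
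\begin{itemize}
\item[(i)] one point which is both a left and a right end;
\item[(ii)] a left end followed by a right end, with the factor $(t^h-t^{h+1})^{-1}$;
\item[(iii)] a right end followed by a left end, with the factor $(t^h-t^{h-1})^{-1}=-t(t^h-t^{h+1})^{-1}$.
\end{itemize}
If the two points in (ii) are joined, we delete them by \ref{local}\,1). The other segments (ii) combine with (iii) by \ref{local}\,2) to give $v/(1-t)$ times (i). Hence the coefficient is
\[
v^N\prod_{i<h}(t^h-t^i)^{-2}\sum_{j=0}^m\binom mj\Big(1+\frac v{1-t}\Big)^j\Big(\frac{t^h}{1-t}\Big)^{m-j}Z_{h,j}.
\]
The map $\delta$ sends the sum over $j$ to $\delta Z_{h,m}\neq0$. So the coefficient is nonzero by \ref{delta}.

Apply a $\Q(t)$-linear form which does not kill this coefficient. By partial fractions it maps the class of $\zeta_n$ to $\sum_{i\leq N}P_i(n)t^{in}$, where $P_i\in\Q(t)[n]$ and $P_h\neq0$. For large $n$ the nonzero terms have different degrees in $t$, so the sum is nonzero.
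\end{proof}

\section{Perfect probes and sites}
For the rest of the paper $h$ is large and odd, $m=7h$, and $\tau=t^{1/2}$. By \ref{walks}, \ref{excess} and \ref{torus} we have
\begin{equation}\label{Z}
\tau^{-a}\delta Z_{h,m}=\sum_{\pi\text{ of corank }2}\delta\sum_{\text{walks split by }\pi}\tau^{\ex}.
\end{equation}
Besides probes, such a $\pi$ has one component with three elements or two components with two. Their union is the {\bf core}. A probe is {\bf perfect} if its excess with every component is zero.

Extend the notation to all integers by $\e_{k+h}=z^{-2}\e_k$, and likewise for $R_k$ and $R_k'$. For a probe $i$ define $\nu_i=\nu_i(j)$ by $L_j\cap\K\e_i=z^{-\nu_i}\O\e_i$. Then $\nu_{i+h}=\nu_i-2$. We refer to $j$ as time.

\begin{Lemma}\label{perfect}
The probe $i$ is perfect if and only if $z^{-\nu_i}R_i\subseteq L_j\subseteq z^{-\nu_i}R_{i+h-1}$ at all times and $R'_k=z^{-7}R_k$ for $k=i-1,i$. In that case $\nu_i(m)=7$.
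\end{Lemma}
\begin{proof}
Let $G_i$ be the part of $\Gamma_0$ in row and column $i$, off the diagonal. It is spanned by the maps $\e_i\mapsto\e_k$ for $i-h<k<i$ and $\e_k\mapsto\e_i$ for $i<k<i+h$. By self-duality, $i$ is perfect if and only if $G_i$ lies in all $H_j$ and equals the corresponding part of $\Gamma'$. The generators are nilpotent, so the first condition says that they preserve all $L_j$. This gives the two inclusions.

Let $f_k=z^{-\nu}\e_i$, where $\nu=\nu_i(m)$ and $1\leq i,k\leq h$. The second condition says that $R'_{k-1}=z^{-\nu}R_{i-1}$ and $R'_k=z^{-\nu}R_i$. Comparing volumes gives $7h+2k=\nu h+2i$. As $h$ is odd, we get $k=i$ and $\nu=7$.
\end{proof}

Let $I$ be a nonempty set of perfect probes. For consecutive elements $i<i'$ of $I+h\Z$ we call $S=\{i+1,\dots,i'-1\}$ a {\bf site}. Sites may be empty, and they are taken modulo $h$. Put $\O^S=\sum_{k\in S}\O\e_k$. The inclusions in \ref{perfect} for all elements of $I$ are equivalent to the following conditions for all sites:
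\begin{equation}\label{sandwich}
\nu_i\geq\nu_{i'},\qquad z^{-\nu_{i'}}\O^S\subseteq L_j,\qquad\text{the projection of $L_j$ to $\K^S$ lies in }z^{-\nu_i}\O^S .
\end{equation}
A site is {\bf open} at time $j$ if $\nu_i>\nu_{i'}$. The differences add up to $2$, so at most two sites are open at any time. The site is {\bf regular} if $1\leq i<i'\leq h$ and $\nu_i-\nu_{i'}\leq1$ at all times. Then $i$ and $i'$ alternate in the word and enclose nine {\bf passes} through $S$. The first of these lies among the first $h$ letters, and the last among the last $h$.

For every site the $R'_k$ with $i\leq k<i'$ form a flag of free submodules of $z^{-7}(R_{i'-1}/R_i)\cong\O^S/z^2\O^S$. We write it as $(1+zY)F'$. Here $F'$ is a complete flag of $\F^S$, and the matrix $Y$ is determined modulo the matrices preserving $F'$. Both are split by $\pi$.

\begin{Lemma}\label{sites}
1) Let $C\neq C'$ be components. If no site meets both, then $\ex(C,C')=0$.

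2) Let $\Omega$ be a union of regular sites which is also a union of components. Put $\fm=\bigoplus_{S\subseteq\Omega}\End(\F^S)$ and $\fa_0=\fm\cap\n_h$. Let $\fa$ be the algebra of all $X\in\fa_0$ which lie in every $H_j$ and preserve the flags $F'$. The total excess of the pairs of components in $\Omega$ is
\[
2\dim\fa_0/\fa+\rank\big(\tr Y[\,\cdot\,,\,\cdot\,]\text{ on }\fa\big).
\]
The same formula holds for each pair separately.
\end{Lemma}
\begin{proof}
Let $\mathfrak D\subseteq M_h(\K)$ be the space of block diagonal matrices, the blocks being the sites and the elements of $I$. Let $\mathfrak U$ be the part of $\Gamma_0$ outside these blocks. It is spanned by maps $\e_l\mapsto\e_k$ with $k<l<k+h$ and $k\leq i\leq l$ for some $i\in I+h\Z$. Each of these is a product of one or two elements of $G_i$. So $\mathfrak U$ lies in all $H_j$ and in $\Gamma'$, and hence in all $\Gamma_j$. By self-duality $\Gamma_j=\mathfrak U\oplus(\Gamma_j\cap\mathfrak D)$, and the same holds for $\Gamma'$. So only $\mathfrak D$ contributes to the excess, which proves 1).

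In 2) we have $z\fm[[z]]\subseteq H_j$ by (\ref{sandwich}). Hence the projection of $H_j^\perp$ to $\fm((z))$ lies in $z\fm[[z]]$. By induction and self-duality the part of $\Gamma_j$ in $\fm((z))$ is $\fa_j+z\fa_j^\perp+z^2\fm[[z]]$. Here $\fa_j=\fa_{j-1}\cap H_j$, and $\perp$ refers to the trace form of $\fm$. Let $\fa'\subseteq\fm$ consist of the nilpotent elements preserving the flags $F'$, so that $\fa=\fa_m\cap\fa'$. Modulo $z^2$ the corresponding part of $\Gamma'$ consists of the elements $X+z([Y,X]+X')$ with $X\in\fa'$ and $X'\in\fa'^\perp$. For given $X$, such an element can lie in $\Gamma_m$ exactly if $X\in\fa$ and $[Y,X]\in\fa_m^\perp+\fa'^\perp=\fa^\perp$. If $r$ is the rank in the statement, the intersection therefore has dimension $\dim\fa-r+\dim(\fa_m+\fa')^\perp$. Its codimension is $\dim\fa_m+\dim\fa_0-2\dim\fa+r$. The earlier steps contribute $\dim\fa_0-\dim\fa_m$. All spaces involved decompose according to pairs of components.
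\end{proof}

\begin{Defn}
A {\bf frame} consists of a partition $\pi$ of corank two, a word, and a nonempty set $I$ of probes. Its walks are the split walks with this word whose set of perfect probes is exactly $I$. Its {\bf weight} is $W=\delta\sum\tau^{\ex}$, the sum running over these walks. This is defined by \ref{torus}. A {\bf core site} is a site which meets the core.
\end{Defn}

\begin{Prop}\label{apart}
Suppose that the core sites of a frame fall into two nonempty classes, and that sites from different classes are never open simultaneously. Then $W=0$.
\end{Prop}
\begin{proof}
On the core, all $L_j$ and $R_k'$ are direct sums according to the two classes. If some component meets both classes, every walk of the frame is therefore split by a fixed proper refinement of $\pi$, and \ref{tree} applies. Otherwise the core consists of two components without a common site. Their mutual excess is zero by \ref{sites}\,1). So each coefficient of $\sum\tau^{\ex}$ is a sum of products of two numbers covered by \ref{tree}.
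\end{proof}

\begin{Prop}\label{small}
Suppose that all core sites of a frame are regular, and that none contains a component with three elements. Then $W=0$.
\end{Prop}
\begin{proof}
We use \ref{sites}\,2) for the union of the core sites. The rest of the excess is fixed by the word. Call the spaces $M=\F^{C\cap S}$ pieces. They have dimension at most two. While $S$ is open, the projection of $L_j$ to $\K^{C\cap S}$ and its intersection with this space give two subspaces of $M$, by (\ref{sandwich}). We call these subspaces, and those induced by the standard flag and by $F'$, marked. The {\bf pattern} of a walk records the dimensions of the marked subspaces and the coincidences between marked lines of a piece. It also records, for each piece, whether $Y$ preserves $F'$ there.

\emph{The number of walks with a given pattern lies in $\cP$.} The marked lines of a piece are counted by a falling factorial. Together with $Y$ they determine the walk of a component which lies in one site. For any other component, the lattice at a given time corresponds to a subspace of the sum of at most two pieces. If there are two, one of them is a line. If the subspace is not a direct sum, we call the lattice mixed. It is then determined by its marked subspaces and an isomorphism between two spaces of dimension one, its slope. Of two consecutive mixed lattices the first determines the slope of the second. All other slopes are free and contribute a factor $v$ each.

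\emph{The dimension of $\fa$.} Consider the part of $\fa$ which maps $C$ to $C'$. Suppose first that the corresponding part of $\fa_0$ involves two sites. Then $C$ and $C'$ are the two core components, and this part of $\fa_0$ has a basis $X_1,X_2$ with one matrix unit from each site. On $\xi_1X_1+\xi_2X_2$ the pattern imposes some of the conditions $\xi_i=0$. In addition there is an equation $\xi_1\sigma'=\xi_2\sigma$ whenever both lattices are mixed, with slopes $\sigma,\sigma'$. Each slope occurs in at most one such equation. So the number of choices for which all ratios $\sigma/\sigma'$ agree is a power of $v$.

In all other cases we have the space of maps $X:M\to M'$ between two pieces which send certain marked subspaces into certain marked subspaces. The number of such maps of rank at most one is determined by the pattern. There can be others only if $M\neq M'$ are planes and the nontrivial conditions prescribe a bijection between two sets of $k$ lines. The first pass excludes this for one of the two directions. For $k\leq3$ the dimension is $4-k$. For $k\geq4$ it is $1$ or $0$, according as the bijection is induced by a projectivity or not. Choosing the projectivity first shows that both possibilities are counted by polynomials.

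\emph{The rank.} It depends only on the form $\tr(Y\,\cdot\,)$ on the spaces $\fa\cap\End(M)$. Such a space is zero unless $M$ is a plane all of whose marked lines coincide. Suppose this holds for $M$, and let $M'$ be another piece of the same site. If it does not hold for $M'$, the form on this pair is given by the natural pairing between the annihilator of a sum of marked subspaces of $M'$ and an intersection of such subspaces, or it is zero. If it holds for both, this part of $\fa$ is spanned by matrix units in suitable bases, and the form links them in chains as in section 3. Either way the pattern determines the rank.

So the number of walks with prescribed values of all $\ex(C,C')$ lies in $\cP$.
\end{proof}

\section{Configurations of points and lines}
The following lemma is the beginning of Glynn's algorithm \cite{glynn}, see also \cite{KKLPW}. The {\bf M\"obius-Kantor configuration} has eight points and the eight collinear triples
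\begin{equation}\label{MK}
B_2A_1A_3,\ B_1A_2A_4,\ B_3A_3A_4,\ DA_1A_4,\ DA_2A_3,\ A_1B_1B_3,\ A_2B_2B_3,\ DB_1B_2 .
\end{equation}

\begin{Lemma}\label{glynn}
Let $\Sigma$ be a set of triples in a set with $r\leq8$ elements. Let $G_\Sigma$ be the number of $r$-tuples of distinct points of the projective plane over $\F$ in which these triples are collinear. Then $G_\Sigma\in\cP$, unless $\Sigma$ is isomorphic to (\ref{MK}). In that case $G_\Sigma\in\cM$ and $\delta G_\Sigma>0$.
\end{Lemma}
\begin{proof}
Merge collinear sets which share two points, as long as possible, and call the results blocks. Suppose some point lies in at most two blocks. Its positions are counted by a polynomial which depends only on the exact set of collinear triples among the other points. Induction and inclusion-exclusion give $G_\Sigma\in\cP$.

Otherwise $\Sigma$ is the Fano plane or (\ref{MK}), since these are the only systems on at most eight points with every point in at least three blocks \cite{glynn}, \cite{KKLPW}. Adding a triple to either leads back to the first case. So modulo $\cP$ we may count realizations without further collinear triples. The Fano plane has none, as $q$ is odd. In (\ref{MK}) take $A_1,A_2,A_3$ as coordinate points and $A_4=(1:1:1)$. Then $D=(0:1:1)$, $B_3=(1:1:y)$, $B_1=(y:1:y)$ and $B_2=(1:0:y)$. The last triple gives $y^2-y+1=0$. Hence the count is $2\omega|PGL_3(q)|=2q^3(q+1)(q^2+q+1)v^2\omega$.
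\end{proof}

Now fix a frame whose core is a component with three elements, contained in a regular site $S$. Put $E=\F^3$. The walk of the core consists of one complete flag $F_r=(F_r^k)$ of $E$ for each pass $r=0,\dots,8$, together with $Y$. The flag $F_0$ is the standard one. We let it vary as well, which multiplies $W$ by $6$.

For a probe $u\in S$ let $k_r(u)$ be the number of core letters preceding it in pass $r$. Write $u<u'$ if $u$ precedes $u'$ in every pass, and let $\iota$ be the number of incomparable pairs of probes in $S$. Put
\[
K_u=\bigcap_rF_r^{k_r(u)},\qquad K^u=\sum_rF_r^{k_r(u)} .
\]
Let $\fa_E$ be the algebra of nilpotent maps of $E$ which preserve all $F_r$. The parts of $\fa$ which belong to $u$ and the core are $K_u$ and the annihilator of $K^u$. Hence
\begin{equation}\label{codim}
\dim\fa_0/\fa=3-\dim\fa_E+\sum_u\dim K^u/K_u+\iota .
\end{equation}
The rank in \ref{sites} involves $Y$ only through the form $\tr(Y\,\cdot\,)$ on $\fa_E$.

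\begin{Lemma}\label{pencil}
The number of walks with $\fa_E\neq0$ and prescribed values of all excesses and of all $\dim K_u$ and $\dim K^u$ lies in $\cP$.
\end{Lemma}
\begin{proof}
If all flags are equal, these values depend only on which of the three entries of $Y$ below the diagonal vanish. Otherwise all elements of $\fa_E$ have rank at most one, since a nilpotent map of rank two preserves only one flag. If $\dim\fa_E=2$, we may assume by duality that all flags have the same point $P$. Their lines lie in the pencil through $P$, and $Y$ matters only through $P+YP$. This is $P$ or a line of the pencil. If $\dim\fa_E=1$, let $P$ be the image and $\ell$ the kernel of a generator. Each flag has point $P$ or line $\ell$, and it matters only whether $Y$ vanishes on the generator. The points on $\ell$ and the lines through $P$, with $0$ and $E$, are closed under sums and intersections. So in both cases everything is determined by coincidences within one or two pencils, and these are counted by falling factorials.
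\end{proof}

\begin{Theorem}\label{positive}
If all core sites of a frame are regular, then $W\equiv W_0\tau^{58}\bmod\tau^{59}$ with $W_0\geq0$. There is a sequence of nine passes through a regular site with eleven elements such that $W_0>0$ whenever this is the only nonempty site.
\end{Theorem}
\begin{proof}
By \ref{small} we may assume that we are in the situation above. The other sites only multiply $W$ by a power of $\tau$. By \ref{pencil} it suffices to consider walks with $\fa_E=0$. Their excess is twice (\ref{codim}). Fix the numbers $d_u=\dim K_u$ and $d^u=\dim K^u$. Together with the word they decide which probes are perfect. We may assume that
\begin{equation}\label{budget}
\sum_u(d^u-d_u)+\iota\leq26 .
\end{equation}
Let $N$ be the number of sequences of flags with these dimensions and $\fa_E=0$. We show that $\delta N\geq0$, and that $\delta N=0$ if (\ref{budget}) is strict.

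\emph{Step 1: making the flags independent.} If $K_u\neq0$ and $K^u\neq E$, then $\fa_E$ contains a map of rank one. So we may assume that $d_u=0$ or $d^u=3$ for each $u$. Call $u$ neutral if both hold. For $\fa_E=0$ we have the identity of indicator functions
\[
[K_u=0]\,[K^u=E]=[K_u=0]+[K^u=E]-1 .
\]
Apply it to the neutral probes. For the other probes omit the condition which follows from $\fa_E=0$. Then drop the condition $\fa_E=0$, using \ref{pencil}. Modulo $\cP$ this writes $N$ as a signed sum of numbers $N'$, with a single positive term if no probe is neutral. In each $N'$ a probe is {\bf upper} ($d^u=3$, and only $\dim K_u$ is prescribed), {\bf lower} ($d_u=0$, and only $\dim K^u$ is prescribed), or neutral and ignored.

Consider families $J=(J_u)$ of subspaces of $E$, indexed by the upper and lower probes and increasing within each of these two classes. Let $n_r(J)$ be the number of flags $F$ with $J_u\subseteq F^{k_r(u)}$ for upper $u$ and $J_u\supseteq F^{k_r(u)}$ for lower $u$. M\"obius inversion gives
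\[
N'=\sum_J\phi(J)\prod_rn_r(J),
\]
where $\dim J_u\geq d_u$ for upper and $\dim J_u\leq d^u$ for lower probes. The increasing families form a lattice of submodules, so its M\"obius function is supported on semisimple quotients. Therefore an upper probe contributes to $\phi(J)$ the factor
\[
(-1)^{k}q^{\binom k2}\binom{l}{k}_{\!q},\qquad k=\dim J_u-d_u,\quad l=\dim\Big(J_u\Big/\sum_{u'<u\text{ upper}}J_{u'}\Big),
\]
and a lower probe contributes the dual factor.

The {\bf configuration} of $J$ consists of the points and lines which are sums of upper or intersections of lower members of $J$, with these labels and with all incidences. Each of $\phi(J)$ and $n_r(J)$ is a polynomial which depends only on the isomorphism type of the configuration. A type with at most seven points is counted by an element of $\cP$. Indeed, its points are counted by \ref{glynn} and inclusion-exclusion, and the number of choices for each line is then a polynomial fixed by the type. By duality the same holds for types with at most seven lines.

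\emph{Step 2: configurations with at least eight points and eight lines.} Let $\alpha$ be the number of distinct points among the upper $J_u$. Let $\beta$ be the number of distinct lines among them which contain at most one of these points. Dually, let $\alpha'$ count the distinct lower lines, and $\beta'$ the distinct lower points on at most one of these lines. Then
\[
\alpha+\binom{\alpha'}2+\beta'\geq8,\qquad\alpha'+\binom\alpha2+\beta\geq8 .
\]
Choose one probe for each object counted. The terms $d^u-d_u$ are at least $2$ for those counted by $\alpha,\alpha'$, and at least $1$ for the others. Comparable probes of one class have nested subspaces. So the left side of (\ref{budget}) is at least $w(\alpha,\beta)+w(\alpha',\beta')$, where
\[
w(\alpha,\beta)=2\alpha+\binom{\alpha+\beta}2\quad(\alpha>0),\qquad w(0,\beta)=\binom{\beta+1}2 .
\]
By duality assume $\alpha\geq\alpha'$. If $\alpha\leq3$, then $\alpha+\beta\geq8-\alpha'$ and $\alpha'+\beta'\geq8-\alpha$, and the sum is at least $32$. If $\alpha\geq6$ or $\alpha'\geq4$, it is at least $27$. The remaining minimal values are
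\[
\begin{array}{c|cccc}
&\alpha'=0&\alpha'=1&\alpha'=2&\alpha'=3\\\hline
\alpha=4&33&30&28&26\\
\alpha=5&26&28&30&29
\end{array}
\]
So (\ref{budget}) is an equality, and eight probes account for its whole left side. In particular no probe is neutral, and only families $J$ of the prescribed dimensions matter. For these $\phi(J)=1$. The eight probes carry either five upper and three lower points, or four upper points, three lower lines and one lower point. In the second case the probe of the lower point is below that of exactly one line.

\emph{Step 3: the sign.} It remains to sum $\prod_r n_r(J)$ over the families whose configuration has eight points. In the first case these are all $8$-tuples of distinct points. In the second case the points are the upper points $A_1,\dots,A_4$, the vertices $B_1,B_2,B_3$ of the triangle of lower lines, and the lower point $D$. They are distinct, $DB_1B_2$ is collinear, and $B_1B_2B_3$ is not.

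The conditions on a flag $(P,\ell)$ say that $P$ is a given point or lies on given sides of the triangle, and that $\ell$ is a given side or contains given points. If they determine $P$ and $\ell$, then $n_r$ is zero or a product of indicator functions of collinear triples. If they determine just one of them, this is multiplied by $1$, by $q+1$, or by $1+q[\ell\text{ is a given side}]$. If they determine neither, then $n_r$ is a fixed element of $\N[q]$ or has the form $q+1+q[A_i\text{ lies on a given side}]$. Hence our sum is a combination, with coefficients in $\N[q]$, of numbers $G_\Sigma$ in the first case. In the second case it is such a combination of numbers $G_\Sigma-G_{\Sigma\cup\{B_1B_2B_3\}}$ with $DB_1B_2\in\Sigma$. The subtracted term lies in $\cP$, since two of its triples share two points. Thus $\delta N\geq0$ by \ref{glynn}.

\emph{Step 4: an example.} Take probes $a_1,\dots,a_4$ and $d$ for the points, and $b_i$ for the side opposite to $B_i$. Write $*$ for a core letter. The first two passes are
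\[
d\,b_3b_2b_1{*}{*}{*}\,a_1a_2a_3a_4,\qquad b_1b_2\,d\,b_3{*}{*}{*}\,a_4a_3a_2a_1 .
\]
The other seven are
\begin{gather*}
{*}b_1b_3{*}a_1a_3{*},\quad{*}b_2b_3{*}a_2a_4{*},\quad{*}b_1b_2{*}a_3a_4{*},\\
{*}d\,b_3{*}a_1a_4{*},\quad{*}d\,b_3{*}a_2a_3{*},\quad{*}b_2a_1{*}{*},\quad{*}b_1a_2{*}{*}.
\end{gather*}
Here the missing letters among $d,b_1,b_2,b_3$ are put in front, in this order, and the missing $a_i$ at the end. We have $\iota=6+5$, and the dimensions of Step 2 give $\sum(d^u-d_u)=15$. The seven passes impose the first seven triples of (\ref{MK}), and $d<b_3$ imposes the last. So $\delta N>0$.
\end{proof}

\section{The number of irreducibles of given degree}
We evaluate (\ref{Z}) modulo $\tau^{59}$. A walk of excess at most $58$ has at most $116$ probes which are not perfect. So we consider only frames with $k=|I|\geq h-120$. The weight of such a frame depends only on the letters outside $I$ and on those of the probes bounding nonempty sites. These are boundedly many. Hence the weights range over a finite set which is independent of $h$.

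The order in which the probes of $I$ move is restricted only by the inequalities $\nu_i\geq\nu_{i'}$ of (\ref{sandwich}). For each parity which occurs among the $\nu_i$, exactly one probe of that parity can move next. Record the number of odd $\nu_i$, $i\in I$, after each move. This identifies the possible orders with the {\bf paths} from $0$ to $k$ which have $7k$ steps $\pm1$ and stay in $[0,k]$.

Fix a small $\eta>0$. Call a path {\bf typical} if it has no $h^\eta$ consecutive equal steps, and if it comes within distance $60$ of $0$ or $k$ only during its first and last $h^\eta$ steps. Put $\Pi=\binom{7h}{3h}$.

\begin{Lemma}\label{paths}
1) The number of paths lies between two positive constant multiples of $\Pi$. The number of those which are not typical is $O(h^{-r}\Pi)$ for every $r$.

2) For a typical path, every site is open during $O(h^\eta)$ steps only. If $i<i'\leq i+60$ lie in $I$ and $\nu_i-\nu_{i'}=2$ at some time, then $i$ is within $O(h^\eta)$ of $1$ or $h$. There are $O(h^\eta)$ sites which are not regular.
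\end{Lemma}
\begin{proof}
There are $\binom{7k}{3k}\asymp\Pi$ sequences of steps. A positive proportion of them begin and end with three steps $+1$. By the reflection principle, the proportion of these which leave $[0,k]$ is at most $2(3/4)^4+o(1)<1$. Next take independent steps, equal to $+1$ with probability $4/7$. They end at $k$ with probability $\asymp h^{-1/2}$. By Hoeffding's inequality, applied from both ends, they give a path which is not typical with probability $O(h\exp(-\kappa h^\eta))$ for some $\kappa>0$. This proves 1).

Let $i<i'$ bound a site. After a move of $i$, the next step of the same sign moves $i'$. This gives the first claim of 2). If $\nu_i-\nu_{i'}=2$ for any $i<i'$ in $I$, then all probes of $I$ not strictly between them have one parity. In the cases considered this happens only during the first and last $h^\eta$ steps. At these times $\nu$ is constant on $I$, except for its first or last $h^\eta$ elements.
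\end{proof}

\begin{Theorem}\label{nonzero}
We have $\delta Z_{h,7h}\neq0$ for all large odd $h$.
\end{Theorem}
\begin{proof}
We first sum over the regular sites which do not meet the core. A {\bf skeleton} is a frame in which all such sites are empty. By \ref{sites}, two probes in a regular site have excess $0$ if their order is the same in all passes, and $2$ otherwise. Given a frame, rearrange every pass through each of these sites into increasing order. Their probes become perfect, no other excess changes, and we obtain a skeleton.

Conversely, call an interval $[i,i']\subseteq I$ of a skeleton admissible if $\nu_i-\nu_{i'}\leq1$ at all times. The frames with this skeleton arise by choosing admissible intervals with disjoint nonempty interiors and permuting the interior probes of each in the last eight passes, so that none of them stays perfect. By (\ref{sandwich}) and \ref{sites}\,1) the other excesses are not affected. Summed over these permutations, an interval with $r$ interior probes multiplies the weight by a polynomial $\varphi_r\in\tau^r\Z[\tau]$ which depends only on $r$. Hence
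\[
\tau^{-a}\delta Z_{h,7h}\equiv\sum_{\text{skeleta}}W\,\Xi\pmod{\tau^{59}},
\]
where $\Xi$ is the sum of the products $\prod\varphi_r$ over all such choices of intervals.

Treat the intervals as independent variables for a moment. Then $\Xi$ is multiplicative over families of intervals which do not overlap each other. So only monomials with connected support occur in $\log\Xi$, as in the usual cluster expansion. Collecting them by their left end gives $\log\Xi\equiv\sum_{i=1}^h\gamma_i$, where $\gamma_i\in\tau\Q[\tau]$ depends only on which subintervals of $[i,i+60]$ are admissible. Let $\gamma$ be its value when all of them are. Then
\begin{equation}\label{final}
\exp(-h\gamma)\,\tau^{-a}\delta Z_{h,7h}\equiv\sum_{\text{skeleta}}W\exp\Big(\sum_i(\gamma_i-\gamma)\Big)\pmod{\tau^{59}}.
\end{equation}
The exponential on the right has constant term $1$, and its coefficients up to $\tau^{58}$ are $O(h^{58})$. For a typical path they are $O(h^{58\eta})$, by \ref{paths}\,2). We consider the coefficient of $\tau^{58}$ in (\ref{final}).

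A skeleton all of whose core sites are regular contributes $W_0\geq0$, by \ref{positive}. Take a typical path with $k=h-11$ and one of its regular sites, of which there are at least $h/2$. Inserting there the nine passes of \ref{positive} gives a skeleton with a fixed value $W_0>0$. So these skeleta contribute at least $\kappa h\Pi$ for a constant $\kappa>0$.

Every path belongs to at most $h^{O(1)}$ skeleta, since only boundedly many letters have to be inserted. By \ref{paths}\,1) the skeleta whose path is not typical contribute $o(\Pi)$.

There remain the skeleta with a typical path, $W\neq0$, and a core site which is not regular. There are at most four core sites. By \ref{apart} each of them is joined to an irregular one by a sequence of core sites in which neighbours are open simultaneously at some time. The other nonempty sites are irregular. By \ref{paths}\,2) each site is open together with only $O(h^\eta)$ others. So for a given path there are $O(h^{4\eta})$ sites which can be nonempty. The letters outside $I$ among the first and last $h$ stay within their sites. All other letters outside $I$ occur while a nonempty site is open. Thus a typical path belongs to $O(h^{r\eta})$ of these skeleta, where $r$ is an absolute constant. Together they contribute $O(h^{(r+58)\eta}\Pi)$.

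For $(r+58)\eta<1$ and large $h$ the coefficient of $\tau^{58}$ in (\ref{final}) is therefore positive.
\end{proof}

Together with \ref{pole} this gives our second main result.

\begin{Theorem}\label{main}
There is an $n_0$ with the following property. For every $n\geq n_0$ there is an $e$ such that no polynomial agrees with $N_{n,e}(q)$ for all sufficiently large primes $q$. In particular the conjectures of Lehrer and Isaacs are false for every $n\geq n_0$.
\end{Theorem}

Since $\zeta_n=\sum v^{|\p|}\zeta_\p$, this also disproves Marberg's conjecture \cite[Conjecture 1.2]{marberg} that the constituents of given degree of a single supercharacter are always counted by a polynomial.

\end{document}
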